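\documentclass[twoside,a4paper,12pt,centertags]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\L}{\operatorname{L}}
\DeclareMathOperator{\Exp}{Exp}

\title[Two-sided estimates for rough kinetic equations]{Fundamental solutions to kinetic equations with rough local or integral diffusion: optimal two-sided estimates}
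\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Kolmogorov-Fokker-Planck equations whose diffusion is a symmetric L\'evy operator modified by measurable coefficients with ellipticity bounds $\lambda\le\Lambda$. We prove that the fundamental solution lies, up to multiplicative constants, between those of the equations with constant coefficients $\kappa_-$ and $\kappa_+$, whenever $0<\kappa_-<\lambda$ and $\kappa_+>\Lambda$. The only assumption on the L\'evy operator is an on-diagonal doubling condition, which is also necessary for bounded kernels. Both endpoints fail in general. As consequences, we obtain the optimal constants in the kinetic Gaussian bounds, the sharp lower bound for rough fractional diffusion, and matching bounds for every non-degenerate symmetric stable diffusion. The parabolic version of the last result was conjectured by Kassmann, Kim and Kumagai.
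\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{AIN2}, building on \cite{AIN1}, P.~Auscher, C.~Imbert and L.~Niebel constructed fundamental solution operators $\Gamma(t,s)$ for
\begin{equation}\label{eq:kin}
(\partial_t+v\cdot\nabla_x)f+\cA f=0,\qquad (t,x,v)\in\R\times\R^d\times\R^d,
\end{equation}
where $\cA$ is a local or integral diffusion in $v$ with rough coefficients. For local diffusion with real coefficients, they proved that these operators have kernels with a Gaussian upper bound. We study here the full analogue of Aronson's theorem \cite{Aro} for \eqref{eq:kin}. Our operator $\cA$ is obtained by inserting real measurable coefficients, with bounds $\lambda\le\Lambda$, in the Dirichlet form of a symmetric L\'evy process. It may have a local part, an integral part or both, and the jump measure may be singular. If $\Gamma^\kappa$ denotes the fundamental solution for the constant coefficient $\kappa$, the main result, Theorem~\ref{thm:main}, reads
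\begin{equation}\label{eq:intro}
C^{-1}\,\Gamma^{\kappa_-}\le\Gamma\le C\,\Gamma^{\kappa_+},\qquad 0<\kappa_-<\lambda\le\Lambda<\kappa_+ .
\end{equation}
It holds under a doubling condition on the maximum of $\Gamma^1$, and \eqref{eq:intro} implies this condition as soon as $\Gamma^1$ is bounded. Definitions and the precise statement are in Section~\ref{sec:setting}.

\medskip

The first part of the paper (Sections~\ref{sec:prelim}--\ref{sec:lower}) contains the proof. No explicit description of $\Gamma^\kappa$ is available in this generality, so we compare the equations directly. For the upper bound, the key observation is that a suitable local $\L^2$ norm of a solution of the rough equation, viewed as a function of its centre, is a \emph{subsolution of a constant coefficient equation}. Any coefficient larger than $\Lambda$ can be used (Proposition~\ref{prop:sub}). For the lower bound, an entropy estimate gives positivity near the diagonal. We then split off from $\cA$ a constant coefficient part and regard it as a random translation of the remaining coefficients. No Harnack inequality is used; the local one is known to fail for integral diffusion \cite{KW}.

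\medskip

The second part (Sections~\ref{sec:stable} and~\ref{sec:local}) treats the two scale invariant cases. For stable diffusion with an arbitrary non-degenerate symmetric spectral measure, all the kernels $\Gamma^\kappa$ are comparable, so that $\Gamma$ is comparable to $\Gamma^1$ (Theorem~\ref{thm:stable}). For local diffusion, \eqref{eq:intro} gives Gaussian bounds with explicit exponents, and we show that neither $\kappa_+=\Lambda$ nor $\kappa_-=\lambda$ is admissible when $d\ge2$ (Theorem~\ref{thm:endpoints}).

\medskip

Let us now place these results in the literature. In the local case, the upper bound of \cite{AIN2} rests on the Moser estimates of F.~Golse, C.~Imbert, C.~Mouhot and A.~F.~Vasseur \cite{GIMV}. Gaussian lower bounds are due to A.~Lanconelli, A.~Pascucci and S.~Polidoro \cite{LPP} and to H.~Dietert and L.~Niebel \cite{DN}. These works do not give the optimal constants in the exponentials. For uniformly parabolic equations, bounds with nearly optimal constants go back to E.~B.~Davies \cite{Dav}; see also \cite{NS}.

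For fractional diffusion with constant coefficients, the sharp two-sided profile was found by H.~Hou and X.~Zhang \cite{HZ}, and by F.~Grube \cite{Gru} when $d=1$. For rough kernels under averaged ellipticity conditions, A.~Loher \cite{Loh} obtained polynomial upper bounds and, for orders larger than one, exponential lower bounds. The work closest to ours is that of P.~Auscher and L.~Niebel \cite{AN}, who prove the upper bound by the Hou--Zhang profile for symmetric kernels comparable to $|v-v'|^{-d-2\beta}$. Theorem~\ref{thm:stable} contains that result and adds the matching lower bound. Complex coefficients and averaged conditions of Boltzmann type are not considered here.

In the parabolic non-local case, the isotropic theory is due to R.~Bass and D.~Levin \cite{BL} and to Z.-Q.~Chen and T.~Kumagai \cite{CK}. M.~Kassmann, K.-Y.~Kim and T.~Kumagai \cite{KKK} treated jumps along the coordinate axes. They conjectured that a symmetric jump intensity comparable to that of any non-degenerate stable process yields a comparable heat kernel. Our proof applies to parabolic equations as well and establishes this for all symmetric stable processes, with coefficients that may depend on time.

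\section{Weak solutions and statement of the estimates}\label{sec:setting}

\subsection{Assumptions and main result}

All functions are real-valued. Let $\sigma$ be a symmetric non-negative $d\times d$ matrix and $\nu$ an even measure on $\R^d\setminus\{0\}$ with $\int\min(1,|h|^2)\,\nu(\mathrm dh)<\infty$. Either may vanish. The associated symbol is
\[
\psi(\xi)=|\sigma\xi|^2+\int(1-\cos(\xi\cdot h))\,\nu(\mathrm dh).
\]
The operator $\cA$ is defined by the forms
\begin{align*}
a_{t,x}(f,g)={}&\int \bA(t,x,v)\,\sigma\nabla_vf\cdot\sigma\nabla_vg\dd v\\
&+\frac12\iint k(t,x,v,v+h)\,(f(v+h)-f(v))(g(v+h)-g(v))\,\nu(\mathrm dh)\dd v .
\end{align*}

\begin{defn}[Admissible coefficients]
For $0<\lambda\le\Lambda$, the class $\cM(\lambda,\Lambda)$ consists of the Borel pairs $(\bA,k)$ such that, everywhere and for all $\xi\in\R^d$,
\[
\bA\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |\bA\xi|^2\le\Lambda\,\bA\xi\cdot\xi,\qquad \lambda\le k(t,x,v,v')=k(t,x,v',v)\le\Lambda .
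\]
\end{defn}

The matrix $\bA$ need not be symmetric; if it is, the conditions mean $\lambda I\le\bA\le\Lambda I$. The second condition is equivalent to $\bA^{-1}\xi\cdot\xi\ge|\xi|^2/\Lambda$, so the class is stable under transposition. We write $\Gamma(t,s)$ for the solution operators of \eqref{eq:kin}, see Section~\ref{sec:operators}, and $\Gamma^\kappa(t,s)$ for those with $\bA=\kappa I$ and $k=\kappa$. Set
\[
\sV(r)=(2\pi)^{-2d}\iint_{\R^{2d}}\exp\Big(-r\int_0^1\psi(\xi-t\xi')\dd t\Big)\dd\xi'\dd\xi .
\]
When $\sV$ is finite, the kernel of $\Gamma^\kappa(s+\tau,s)$ is continuous, with maximum $\tau^{-d}\sV(\kappa\tau)$. Our assumption is that, for some $D$,
\begin{equation}\label{eq:D}\tag{D}
\sV(r)\le D\,\sV(2r)<\infty\qquad\text{for all }r>0 .
\end{equation}

\begin{thm}[Two-sided estimates for the fundamental solution]\label{thm:main}
Assume \eqref{eq:D} and let $0<\kappa_-<\lambda\le\Lambda<\kappa_+$. There is $C$, depending only on $d,D,\lambda,\Lambda,\kappa_\pm$, such that for all $(\bA,k)\in\cM(\lambda,\Lambda)$ and all $s<t$, the operator $\Gamma(t,s)$ has an integral kernel, and
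\begin{equation}\label{eq:main}
C^{-1}\Gamma^{\kappa_-}(t,x,v,s,y,w)\le\Gamma(t,x,v,s,y,w)\le C\,\Gamma^{\kappa_+}(t,x,v,s,y,w)
\end{equation}
for almost every $(x,v,y,w)$. Conversely, if $\sV$ is finite and the upper bound holds for $\lambda=\Lambda=1$, $\kappa_+=2$ and all $s<t$, then \eqref{eq:D} holds.

The same assertions are true for the parabolic equation $\partial_tf+\cA f=0$ on $\R\times\R^d_v$, with $\sV(r)=(2\pi)^{-d}\int\e^{-r\psi(\xi)}\dd\xi$.
\end{thm}

\begin{rem}[Examples]\label{rem:examples}
Suppose that $\psi>0$ off the origin and that $\psi(b\xi)\ge2\psi(\xi)$ for some $b>1$ and all $\xi$. Then the exponent in $\sV$ grows at least like a power, and a dilation gives \eqref{eq:D} with $D=b^{2d}$. This covers $|\xi|^2+|\xi|^{2\beta}$, $\sum_i|\xi_i|^{2\beta_i}$ and truncated stable symbols. If $\psi$ is homogeneous of degree $2\beta$, one can take $D=2^{d/\beta}$. The constant in \eqref{eq:main} is then independent of the spectral measure and stays bounded as $\beta\to1$.
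\end{rem}

\subsection{Reduction and notation}

Translating time and dividing $t$ and $x$ by $\tau$ replaces $\psi$ by $\tau\psi$ and preserves $D,\lambda,\Lambda$. It therefore suffices to estimate $\Gamma(1,0)$, and all times now lie in $[0,1]$. We also replace $f$ by $f(t,x+tv,v)$. This removes the transport term. An increment $h$ of the velocity becomes the increment $M_th=(-th,h)$ of the variable $z=(x,v)\in\R^N$, where $N=2d$. In the parabolic case we take $N=d$ and $M_t=I$. Write
\[
\nabla_t=\sigma M_t^T\nabla_z,\qquad f'=f(z+M_th),\qquad\delta_hf=f'-f .
\]
Keeping the same letters for the transformed objects, the equation is $\langle\partial_tf,g\rangle+a_t(f,g)=0$, with
\begin{equation}\label{eq:form}
a_t(f,g)=\int\bA\nabla_tf\cdot\nabla_tg\dd z+\frac12\iint k\,\delta_hf\,\delta_hg\,\nu(\mathrm dh)\dd z .
\end{equation}
The symmetry of $k=k(t,z,h)$ now means invariance under $(z,h)\mapsto(z+M_th,-h)$. Note that $\cM(\lambda,\Lambda)$ is stable under translations in $z$, even if different translations are used on different time intervals.

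We denote by $\cE_t$ the form with $\bA=I$ and $k=1$. Its symbol is $\psi_t(\zeta)=\psi(M_t^T\zeta)$. For an interval $J=[s,t]$, let $\Psi_J=\int_J\psi_r\dd r$, and let $p^\kappa_J$ be the even probability density with Fourier transform $\e^{-\kappa\Psi_J}$. Then $\Gamma^\kappa(t,s)g=p_J^\kappa*g$. We set
\[
p^\kappa=p^\kappa_{[0,1]},\qquad V=p^1(0)=\sV(1),\qquad d_*=d+\log_2D .
\]
A change of variables gives $p_J^\kappa(0)=|J|^{-d}\sV(\kappa|J|)$, without the factor $|J|^{-d}$ in the parabolic case. Hence \eqref{eq:D} implies
\begin{equation}\label{eq:doubling}
p_J^\kappa(0)\le D\,p_J^{2\kappa}(0),\qquad V\le p^1_J(0)\le DV|J|^{-d_*}.
\end{equation}
We also have, with an absolute constant,
\begin{equation}\label{eq:average}
\psi_t\le C\,\Psi_J\qquad\text{for }t\in[0,1]\text{ and }J\subset[0,1]\text{ with }|J|=1/4 .
\end{equation}
Indeed, $\sqrt\psi$ is even and subadditive, so $m(t)=\psi_t(\zeta)^{1/2}$ satisfies $m(2t_1-t_2)\le2m(t_1)+m(t_2)$. For $t\in J$, take $t_1=t\pm u$ and $t_2=t\pm2u$ with $0<u<1/16$, the sign being chosen so that both lie in $J$. Squaring and averaging in $u$ proves \eqref{eq:average} for $t\in J$. The same inequality extends a bound on $m$ from an interval to its triple, and two such steps cover $[0,1]$.

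Until the end of Section~\ref{sec:lower}, the positive constants $c,C$ depend only on $d,D,\lambda,\Lambda$ and on the parameters $K,\kappa,R$ of the statement at hand. For a positive operator $S$ and $0\le H\in\L^1$, we write $S\le H$ if $Sg\le H*g$ for all $0\le g\in\L^2$, and similarly $S\ge H$. A \emph{bump in a set $E$} is a bounded probability density vanishing outside $E$.

\subsection{Fundamental solution operators}\label{sec:operators}

The theory of \cite{AIN1,AIN2} is written for the Sobolev spaces $\mathrm H^\beta_v$. We give the short argument for general $\psi$. Let $\cH$ be the Hilbert space of functions on $(s,1)\times\R^N$ with squared norm $\int_s^1(\|f\|_2^2+\cE_t(f,f))\dd t$. Test functions are dense in $\cH$. A \emph{weak solution} with datum $g\in\L^2$ at time $s$ is an $f\in\cH$ such that
\[
-\iint f\,\partial_t\phi+\int_s^1a_t(f,\phi)\dd t=\int g\,\phi(s)\qquad\text{for all }\phi\in \mathrm C_c^\infty([s,1)\times\R^N).
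\]
It exists by the theorem of Lions \cite[Chapter III]{Lio}, applied to $\e^{-Ct}f$, and $\partial_tf\in\cH'$. Let $f_n$ be mollifications of $f$ in $z$. The norms of $\cH$ and $\cH'$ are given by Fourier multipliers, so $f_n\to f$ in $\cH$ and $\partial_tf_n\to\partial_tf$ in $\cH'$. Moreover $f_n\in \mathrm H^1_t\L^2_z$. Differentiating $\|f_n-f_m\|_2^2$ shows that $f_n\to f$ in $\mathrm C([s,1];\L^2)$, and that $\frac{\mathrm d}{\mathrm dt}\|f\|_2^2=2\langle\partial_tf,f\rangle$. This identity holds for any element of $\cH$ with time derivative in $\cH'$. It gives uniqueness, and we set $\Gamma(t,s)g=f(t)$.

As in \cite[Section 3]{AIN2}, uniqueness gives the Chapman-Kolmogorov relation. The polarized identity shows that $\Gamma(t,s)^*$ solves the backward equation with coefficients $(\bA^T,k)$, and it gives Duhamel's formula for sources in $\L^2$. All of this remains valid if $a_t$ is perturbed by a uniformly bounded measurable family of operators on $\L^2$. Reversing time replaces $M_t$ by $M_{1-t}$, which preserves \eqref{eq:doubling} and \eqref{eq:average}. Each estimate below therefore has a counterpart for the adjoints.

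We shall use the chain rule
\begin{equation}\label{eq:chain}
\frac{\mathrm d}{\mathrm dt}\int w\,\Phi(f)\dd z=\int\partial_tw\,\Phi(f)\dd z-a_t(f,w\,\Phi'(f)),
\end{equation}
where $w(t,z)$ is bounded and Lipschitz, $\Phi'$ is Lipschitz and $\Phi(0)=\Phi'(0)=0$. It follows by differentiating $\int w\Phi(f_n)$, because $w\Phi'(f_n)$ is bounded in $\cH$ and converges in $\L^2$, hence weakly in $\cH$. If in addition $w\in \mathrm H^1_{t,z}$, then $w$ is an admissible test function and the condition $\Phi'(0)=0$ may be dropped. Taking $w=1$ and $\Phi(u)=(\pm u-m)_+^2$ with $m\ge0$, we see that $\Gamma(t,s)$ is positive and contracts the $\L^\infty$ norm. By duality and interpolation it contracts every $\L^p$ norm.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{On-diagonal bound}

We obtain smoothing by comparison with the constant coefficient equation, an idea used in another form in \cite{PP}.

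\begin{lem}[On-diagonal bound]\label{lem:diag}
We have $\|\Gamma(t,s)\|_{\L^1\to\L^\infty}\le CV(t-s)^{-d_*}$. In particular, $\Gamma(t,s)$ has a bounded non-negative kernel.
\end{lem}

\begin{proof}
Let $g\in\L^2$ with $\|g\|_1=1$, and let $f(t)=\Gamma(t,s)g$. For $s\le r<t$, put $u(t)=p^1_{[r,t]}*f(r)$ and $w=f-u$. Then
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|w\|_2^2=\cE_t(f,w)-a_t(f,w)-\cE_t(w,w)\le C\cE_t(f,f)\le-C\frac{\mathrm d}{\mathrm dt}\|f\|_2^2 .
\]
Since $w(r)=0$ and $\|u(t)\|_2^2\le p^1_{[r,t]}(0)$, we get
\[
\|f(t)\|_2^2\le CV(t-r)^{-d_*}+C(\|f(r)\|_2^2-\|f(t)\|_2^2).
\]
Thus $\|f(t)\|_2^2\le\theta\|f(r)\|_2^2+CV(t-r)^{-d_*}$ with $\theta=C/(1+C)<1$. Choose $b\in(0,1)$ with $\theta b^{-d_*}<1$ and iterate along the times $s+b^j(t-s)$. The remainder is at most $\theta^j\|g\|_2^2$, so $\|f(t)\|_2^2\le CV(t-s)^{-d_*}$. We conclude with the adjoint estimate, the Chapman-Kolmogorov relation and the Dunford--Pettis theorem.
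\end{proof}

\subsection{A distance adapted to the symbol}

Let $J_-=[\frac14,\frac12]$ and $J_+=[\frac12,\frac34]$. Let $\fm$ be the restriction of the finite measure
\[
V^{-1}(2\pi)^{-N}\big(\e^{-\Psi_{J_-}}+\e^{-\Psi_{J_+}}\big)\dd\zeta
\]
to a centred ball so large that the discarded mass is at most $1/8$. Define
\[
\rho(z)^2=\int(1-\cos(\zeta\cdot z))\,\fm(\mathrm d\zeta),\qquad U=\{\rho\le1/8\}.
\]
The function $\rho\ge0$ is even, subadditive and Lipschitz. So is the length function
\[
\ell(z)=\inf\Big\{\sum_{i=1}^n\rho(z_i)\,;\ n\ge1,\ z_i\in U,\ \sum_{i=1}^n z_i=z\Big\},
\]
and $\ell=\rho$ on $U$. The Euclidean Lipschitz constants are only used qualitatively. We set $B_R=\{\ell<R\}$.

\begin{lem}[Properties of the distance]\label{lem:geom}\leavevmode
\begin{enumerate}
\item[(i)] The sets $B_R$ are open and bounded, $V|B_1|\ge c$ and $V|B_R|\le C\e^{CR}$, with $C$ independent of $R$.
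\item[(ii)] For all $t$, $\|\nabla_t\ell\|_\infty^2+\int\rho(M_th)^2\,\nu(\mathrm dh)\le C$.
\item[(iii)] If $n=\lceil16R+1\rceil$, then $p^n_{J_\pm}\ge c_RV$ on $B_R$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:average}, \eqref{eq:doubling} and $u\e^{-u}\le\e^{-u/2}$, we have $\int\psi_t\dd\fm\le C$. Where $\ell$ is differentiable,
\[
|e\cdot\nabla\ell|^2\le\lim_{\varepsilon\to0}\varepsilon^{-2}\rho(\varepsilon e)^2=\frac12\int(\zeta\cdot e)^2\,\fm(\mathrm d\zeta).
\]
Summing over the columns $e$ of $M_t\sigma$, we find that the left-hand side in (ii) is at most $\int\psi_t\dd\fm$. This proves (ii).

Let $J=J_\pm$. Fourier inversion gives $p^1_J(0)-p^1_J(z)\le V(\rho(z)^2+\frac14)$, whence
\begin{equation}\label{eq:near}
p^1_J\ge V/2\quad\text{on }\{\rho\le1/2\}.
\end{equation}
Since $p_J^1$ has mass one and vanishes at infinity, this set is bounded and has measure at most $2/V$. Next, $\int\rho^2p^\kappa=\int(1-\e^{-\kappa\Psi_{[0,1]}})\dd\fm\le C\kappa$ for all $\kappa$. For a small fixed $\kappa$, the density $p^\kappa\le CV$ thus gives mass at least $1/2$ to $\{\rho\le1/16\}$. This set therefore has measure at least $c/V$, and it is contained in $U\subset B_1$.

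Write $U_n$ for the $n$-fold sum of $U$. Let $E\subset U_2$ be maximal with mutual $\rho$-distances larger than $1/8$. The translates of $\{\rho\le1/16\}$ by points of $E$ are disjoint and lie in $\{\rho\le1/2\}$, so $\#E\le C$. As $U_2\subset E+U$, induction gives $|U_n|\le C^n/V$. Given a decomposition $z=\sum z_i$ with $z_i\in U$ and $\sum\rho(z_i)<R$, we may merge two terms with $\rho\le1/16$ as long as there are two of them. Hence $B_R\subset U_n$ for $n\ge16R+1$, and (i) follows.

For (iii), we show that $p_J^n\ge c_nV$ on $U_{n+1}$. The case $n=1$ follows from \eqref{eq:near}. If $z_1\in U_n$ and $z_2\in U_2$, then by induction and \eqref{eq:near},
\[
p_J^{n+1}(z_1+z_2)\ge\int_Up_J^n(z_1+y)\,p^1_J(z_2-y)\dd y\ge\tfrac12c_nV^2|U|\ge c_{n+1}V.\qedhere
\]
\end{proof}

\subsection{Small jumps}

Following Meyer \cite{Mey}, we split $\nu=\nu_t^\flat+\nu_t^\sharp$, where $\nu_t^\flat$ is the restriction of $\nu$ to $\{h\,;\,M_th\in U\}$. Let $\mu_t^\sharp$ be the image of $\nu_t^\sharp$ under $M_t$. Its mass is at most $C$ by Lemma~\ref{lem:geom}(ii). Replacing $\nu$ by $\nu_t^\flat$ in \eqref{eq:form} is thus a bounded perturbation. It defines a form $a^\flat_t$ and operators $Q(t,s)$, which are again positive contractions. For the constant coefficient $\kappa$, the equation is $\partial_tu=\kappa L_t^\flat u$, where
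\[
L_t^\flat u=\Delta_tu+\frac12\int(\delta_hu+\delta_{-h}u)\,\nu^\flat_t(\mathrm dh),\qquad\Delta_t=\nabla_t\cdot\nabla_t .
\]
It is solved by convolution with even probability densities $q_J^\kappa$, and we put $q^\kappa=q^\kappa_{[0,1]}$.

\begin{lem}[Comparison and conservation]\label{lem:cons}
For $0\le g\in\L^2$,
\begin{equation}\label{eq:meyer}
c\,Q(t,s)g\le\Gamma(t,s)g\le Q(t,s)g+\Lambda\int_s^tQ(t,r)\big(\mu_r^\sharp*\Gamma(r,s)g\big)\dd r .
\end{equation}
If $g$ has compact support, then $\int Q(t,s)g=\int g$.
\end{lem}

\begin{proof}
By the symmetry of $k$, the form $a_t-a_t^\flat$ corresponds to the operator $f\mapsto bf-\mathcal Jf$, where $b=\int k\dd\nu_t^\sharp$ and $\mathcal Jf=\int kf'\dd\nu_t^\sharp$. We have $0\le b\le C$, and $0\le\mathcal Jf\le\Lambda\mu_t^\sharp*f$ for $f\ge0$. Duhamel's formula for $\Gamma(t,s)g$ and for $\e^{C(t-s)}\Gamma(t,s)g$ gives \eqref{eq:meyer}.

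Now let $f(t)=Q(t,s)g$, $G_t(f)=|\nabla_tf|^2+\int(\delta_hf)^2\dd\nu_t^\flat$ and $w=\e^{\min(|z|,n)}$. Since $U$ is bounded, the identity $\delta_h(w^2f)=w'^2\delta_hf+f\delta_h(w^2)$ and Young's inequality give
\[
a_t^\flat(f,w^2f)\ge c'\int w^2G_t(f)-C'\int w^2f^2 .
\]
Here $c',C'$ may depend on $\psi$ but not on $n$. By \eqref{eq:chain} and Gronwall's lemma,
\begin{equation}\label{eq:weighted}
\iint\e^{2|z|}\big(f^2+G_t(f)\big)\dd z\dd t<\infty ,
\end{equation}
so $G_t(f)^{1/2}$ is integrable. Test the equation with $\phi_n=\phi(\cdot/n)$, where $\phi\in\mathrm C_c^\infty$ and $\phi(0)=1$. As $G_t(\phi_n)\to0$ uniformly, the mass is conserved.
\end{proof}

We need a crude decay estimate. Its proof is Davies' method in the $\L^p$ form of \cite{CKS}. A similar interpolation and iteration is used for kinetic equations in \cite{AN}.

\begin{lem}[Crude decay]\label{lem:crude}
There is $R_0\le C$ such that for all $R>0$, all bumps $g$ in $B_R$ and all $s\le t$,
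\[
Q(t,s)g\le CV\ \text{ outside }B_{R+d_*},\qquad\int_{B_{R+R_0}}Q(t,s)g\ge\frac34 .
\]
Given $K>0$, we may also arrange that $\int_{B_{R_0}}q_J^K\ge3/4$ for all $J$.
\end{lem}

\begin{proof}
Let $\phi=\pm\gamma\min(\ell(\cdot-z_0),n)$ with $\gamma>0$, let $p\ge2$, and let $f\ge0$ be a bounded solution for $a^\flat_t$. Constants are independent of $\gamma,p,n,z_0$. By \eqref{eq:chain},
\[
\frac{\mathrm d}{\mathrm dt}\int\e^{p\phi}f^p=-p\,a_t^\flat(f,\e^{p\phi}f^{p-1}).
\]
By Young's inequality, the local part of the right-hand side is at most $p^2\Lambda\int|\nabla_t\phi|^2\e^{p\phi}f^p$. By symmetry, the integral part equals
\[
p\iint_{f'>f}k\,(f'-f)\big(\e^{p\phi}f^{p-1}-\e^{p\phi'}f'^{\,p-1}\big)\dd\nu_t^\flat\dd z .
\]
Put $b=\phi-\phi'$, so that $|b|\le\gamma\rho(M_th)\le\gamma/8$. The product of the two brackets is positive only if $b>0$ and $f'\le\e^{2b}f$. It is then at most
\[
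(\e^{2b}-1)(1-\e^{-pb})\,\e^{p\phi}f^p\le2pb^2\e^{2b}\,\e^{p\phi}f^p .
\]
Write $Q=Q(t,s)$ and $\tau=t-s$. Lemma~\ref{lem:geom}(ii) and Gronwall's lemma give $\|\e^\phi Q\e^{-\phi}\|_{p\to p}\le\exp(Cp\tau\e^{\gamma/2})$.

For $g\ge0$, the Cauchy-Schwarz inequality gives $(\e^\phi Q\e^{-\phi}g)^2\le(\e^{2\phi}Q\e^{-2\phi}g)\,Qg$. Also $\|Q\|_{p\to\infty}\le(CV\tau^{-d_*})^{1/p}$, by Lemma~\ref{lem:diag}, \eqref{eq:meyer} and interpolation. Hence
\[
\|\e^\phi Q\e^{-\phi}\|_{p\to2p}\le(CV\tau^{-d_*})^{1/(2p)}\exp(Cp\tau\e^\gamma).
\]
We compose these bounds with $p=2^j$ on consecutive intervals of length $3\cdot4^{-j}\tau$, $j\ge1$. Using the continuity of solutions in $\L^2$ to pass to the limit, we obtain
\[
\|\e^\phi Q\e^{-\phi}\|_{2\to\infty}\le(CV\tau^{-d_*})^{1/2}\exp(C\tau\e^\gamma).
\]
Combine this with the adjoint estimate on two half-intervals, let $n\to\infty$ and let $z_0$ range over a countable dense set. The kernel of $Q$ then satisfies, almost everywhere,
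\[
Q(z,y)\le CV\tau^{-d_*}\exp\big(-\gamma\ell(z-y)+C\tau\e^\gamma\big).
\]
By Lemma~\ref{lem:geom}(i), there is $0<\gamma_0\le C$ with $V\int\e^{-\gamma_0\ell}\le C$. The choice $\gamma=\gamma_0+1+\log(1/\tau)$ gives $Q(z,y)\le CV\e^{-(\gamma_0+1)\ell(z-y)}$ when $\ell(z-y)\ge d_*$. This proves the first claim. It also bounds the mass of $Qg$ outside $B_{R+R_0}$ by $C\e^{-R_0}$ for $R_0\ge d_*$, and the second claim follows from Lemma~\ref{lem:cons}. The same kernel bound applies to $q_J^K$.
\end{proof}

\subsection{Adding translation invariant jumps}

The next lemma adapts the Poisson perturbation argument of N.~V.~Krylov and E.~Priola \cite{KP}; see \cite{MMP} for Kolmogorov operators. These authors use it for Schauder and $\L^p$ estimates. For a finite measure $\mu$, let $\Exp(\mu)=\sum_{n\ge0}\mu^{*n}/n!$.

\begin{lem}[Adding jumps]\label{lem:add}
Let $\mathcal S$ be the set of all families $\Gamma$, or the set of all families $Q$, with coefficients in $\cM(\lambda,\Lambda)$. Assume that $S(1,0)\le H$ for every $S\in\mathcal S$. Let $(\mu_t)$ be a measurable family of positive measures on $\R^N$ with bounded masses, and $\bar\mu=\int_0^1\mu_t\dd t$. If $S\in\mathcal S$, $0\le g\in\L^2$ and $u\in\mathrm C([0,1];\L^2)$ satisfy
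\[
u(t)\le S(t,0)g+\int_0^tS(t,r)(\mu_r*u(r))\dd r\qquad(0\le t\le1),
\]
then $u(1)\le\Exp(\bar\mu)*H*g$. The same holds with the inequalities on $S(1,0)$, $u(t)$ and $u(1)$ all reversed.
\end{lem}

\begin{proof}
Let $T_yg=g(\cdot-y)$. Iterate the inequality; the remainder after $n$ steps has norm $O(C^n/n!)$. The term of order $n$ is the integral of
\[
S(1,t_n)T_{y_n}S(t_n,t_{n-1})\cdots T_{y_1}S(t_1,0)g
\]
against $\prod_i\mu_{t_i}(\mathrm dy_i)\dd t_i$ over $0<t_1<\dots<t_n<t_{n+1}=1$. This function equals $T_{y_1+\dots+y_n}\widetilde S(1,0)g$, where the coefficients of $\widetilde S$ on $(t_j,t_{j+1})$ are those of $S$ evaluated at $z+y_1+\dots+y_j$. Since $\widetilde S\in\mathcal S$, it is bounded by $T_{y_1+\dots+y_n}(H*g)$. The integral of this bound is $\bar\mu^{*n}*H*g/n!$. The reversed case is identical.
\end{proof}

\section{Upper estimates}\label{sec:upper}

The aim of this section is the following bound.

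\begin{prop}[Averaged upper bound]\label{prop:upper}
For every $K>\Lambda$ there is $R\le C$ such that $\Gamma(1,0)\le CV\,\one_{B_R}*p^K$.
\end{prop}

\subsection{Local $\L^2$ norms are subsolutions}

Let $c_\theta=(1-\theta)^2\theta^\theta$, which tends to $1$ as $\theta\to0$. We fix $\theta\in(0,1/3]$ with $Kc_\theta\ge\Lambda$.

\begin{prop}[Subsolution property]\label{prop:sub}
Let $u\in\mathrm C_c^\infty(\R^N)$, $\eta_t=q^K_{[0,t]}*u-\frac12$ and $\chi_t=(\eta_t)_+^{1/\theta}$. Let $f(t)=Q(t,0)g$ with $0\le g\in\L^2$, and set
\[
F_\varepsilon(t,y)=\Big(\varepsilon^2+\int\chi_t(z-y)^2f(t,z)^2\dd z\Big)^{1/2}.
\]
For $\varepsilon>0$, the function $F_\varepsilon$ has bounded continuous derivatives up to order two in $y$. For every $y$ it is absolutely continuous in $t$, and $\partial_tF_\varepsilon\le KL_t^\flat F_\varepsilon$ for almost every $t$.
\end{prop}

The jumps are handled by an elementary inequality, which we prove afterwards. Let $\varphi(x)=(x^\theta-1)/\theta$. For non-negative square integrable functions $X,Y$ on a measure space, with $X\ne0$, define
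\[
\cR(X,Y)=\|X\|\,\|Y\|-\|X\|^2-\int_{X>0}X^2\varphi(Y/X),
\]
where $\|\cdot\|$ is the $\L^2$ norm.

\begin{lem}\label{lem:elem}
For such $X$ and all non-negative $Y,Z\in\L^2$,
\[
\cR(X,Y)+\cR(X,Z)\ge c_\theta\big(\|(Y-X)_+\|\,\|(X-Z)_+\|+\|(X-Y)_+\|\,\|(Z-X)_+\|\big).
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
The function $\chi$ has bounded continuous derivatives up to order two in $z$ and is Lipschitz in $t$. With \eqref{eq:chain}, this gives the regularity of $F=F_\varepsilon$. By translation, it suffices to prove the inequality at $y=0$. Put $W=\theta^{-1}\eta_+^{2/\theta-1}f^2$. Since $\partial_t\eta=KL_t^\flat\eta$, \eqref{eq:chain} gives
\begin{equation}\label{eq:dF}
F\partial_tF=K\int W\,L_t^\flat\eta\dd z-a_t^\flat(f,\chi^2f).
\end{equation}

Step 1: the rough term. From $|\bA\xi|^2\le\Lambda\bA\xi\cdot\xi$ we get $-\bA\nabla_tf\cdot\nabla_t(\chi^2f)\le\Lambda f^2|\nabla_t\chi|^2$. Moreover, $-\delta_hf\,\delta_h(\chi^2f)=ff'(\delta_h\chi)^2-(\delta_h(\chi f))^2$. Hence
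\begin{equation}\label{eq:rough}
-a_t^\flat(f,\chi^2f)\le\Lambda I,\qquad I:=\int f^2|\nabla_t\chi|^2\dd z+\frac12\iint ff'(\delta_h\chi)^2\dd\nu_t^\flat\dd z .
\end{equation}

Step 2: the local part of $L_t^\flat F$. Add to $\R^N$ one point of unit mass. Let $X_y$ be the function equal to $\chi(\cdot+y)f$ on $\R^N$ and to $\varepsilon$ at the extra point. Then $\|X_y\|=F(t,-y)$. The function $y\mapsto\|X_0\|\|X_y\|-\langle X_0,X_y\rangle$ is non-negative and vanishes at $0$, so its Hessian there is non-negative. Therefore
\begin{equation}\label{eq:loc}
F\Delta_tF\ge\int f^2\chi\Delta_t\chi=\int W\Delta_t\eta+(1-\theta)\int f^2|\nabla_t\chi|^2 .
\end{equation}

Step 3: the integral part. Fix $h$ and let $y=M_th$. We have $W=0$ where $X_0=0$. Elsewhere $W\delta_h\eta\le W(\eta'_+-\eta)=X_0^2\,\varphi(X_y/X_0)$. Since $\varphi(1)=0$, the extra point does not contribute to the integral in $\cR$, and
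\[
F\,(\delta_hF+\delta_{-h}F)-\int W(\delta_h\eta+\delta_{-h}\eta)\ge\cR(X_0,X_y)+\cR(X_0,X_{-y}).
\]
On the other hand,
\[
\int ff'(\delta_h\chi)^2\dd z=\int(X_y-X_0)(z)\,(X_0-X_{-y})(z+y)\dd z .
\]
Split the last integral according to the sign of $\delta_h\chi$. By the Cauchy-Schwarz inequality and Lemma~\ref{lem:elem}, it is at most $c_\theta^{-1}(\cR(X_0,X_y)+\cR(X_0,X_{-y}))$. Integrating against $\frac12\nu_t^\flat$ and adding \eqref{eq:loc}, we obtain
\[
FL_t^\flat F\ge\int W\,L_t^\flat\eta\dd z+c_\theta I .
\]
With \eqref{eq:dF} and \eqref{eq:rough}, this gives $F\partial_tF\le KFL_t^\flat F-(Kc_\theta-\Lambda)I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:elem}]
By homogeneity, assume $\|X\|=1$. Let $\Theta(u)=u-\varphi(1+u)$ for $u\ge-1$, and let $P_\pm=\|(Y-X)_\pm\|$, so that $P_-\le1$. We first claim that
\begin{equation}\label{eq:onesided}
\cR(X,Y)\ge\Theta(P_+)+\Theta(-P_-).
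\end{equation}
Let $Y_1=\max(X,Y)$ and $Y_2=\min(X,Y)$. Then $\|Y_1\|^2+\|Y_2\|^2=1+\|Y\|^2$ and $\|Y_2\|\le\min(1,\|Y\|)$. Concavity of the square root gives $\|Y_1\|+\|Y_2\|\le1+\|Y\|$. Hence $\cR(X,Y)\ge\cR(X,Y_1)+\cR(X,Y_2)$.

Put $m=\int X(Y-X)_+\in[0,P_+]$. Jensen's inequality for the probability density $X^2$ gives
\[
\cR(X,Y_1)\ge(1+2m+P_+^2)^{1/2}-1-\varphi(1+m).
\]
On $[0,P_+]$, the derivative of the right-hand side in $m$ is at most $(1+m)^{-1}-(1+m)^{\theta-1}\le0$. Its value at $m=P_+$ is $\Theta(P_+)$. Thus $\cR(X,Y_1)\ge\Theta(P_+)$.

Next write $Y_2=(1-n)X$ with $0\le n\le1$, so that $P_-^2=\int X^2n^2$. Since $\|Y_2\|\ge\int XY_2$, we have $\cR(X,Y_2)\ge\int X^2\Theta(-n)$. The power series of $\Theta(-n)$ has non-negative coefficients and starts at order two. So $\Theta(-n)$ is an increasing convex function of $n^2$, and Jensen's inequality gives $\cR(X,Y_2)\ge\Theta(-P_-)$. This proves \eqref{eq:onesided}.

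It remains to show that $\Theta(a)+\Theta(-b)\ge c_\theta ab$ for $a\ge0$ and $0\le b\le1$. Let $\Theta_0(u)=u-\log(1+u)$. Both $\Theta$ and $\Theta_0$ vanish at $0$ with their first derivatives, and $\Theta''=(1-\theta)(1+u)^\theta\,\Theta_0''$. Hence $\Theta\ge(1-\theta)\theta^\theta\Theta_0$ on $[\theta-1,\infty)$. With $\tilde b=(1-\theta)b$, we have $\Theta(-b)\ge\Theta(-\tilde b)$, while $\log x\le x-1$ gives
\[
\Theta_0(a)+\Theta_0(-\tilde b)=a-\tilde b-\log\big((1+a)(1-\tilde b)\big)\ge a\tilde b.\qedhere
\]
\end{proof}

\subsection{A barrier argument}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Step 1: cut-offs. Let $R_0$ be as in Lemma~\ref{lem:crude}. For $r\ge1$, choose $u^r\in\mathrm C_c^\infty$ with $\one_{B_{r+R_0}}\le u^r\le\one_{B_{r+R_0+1}}$, and put $u_t^r=q^K_{[0,t]}*u^r$. Then $u_t^r\ge3/4$ on $B_r$ and $u_t^r\le1/4$ outside $B_{r+2R_0+1}$. We use Proposition~\ref{prop:sub} with $u=u^1$ and with a bump $g$ in $B_1$. Thus $c\one_{B_1}\le\chi_t\le\one_{B_{2R_0+2}}$.

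Let $R_1=2R_0+3+d_*$. If $\ell(y)\ge R_1$, then $\chi_t(\cdot-y)$ vanishes on $B_{1+d_*}$. For such $y$ we have $F_0(0,y)=0$, and Lemma~\ref{lem:crude} gives $F_0(t,y)^2\le CV\int f(t)\le CV$ for all $t$. At $t=1/2$, the last bound holds for all $y$, by Lemma~\ref{lem:diag} and \eqref{eq:meyer}. We may therefore fix $C_1\le C$, independent of $\varepsilon$, so that
\[
G=F_\varepsilon-\varepsilon-C_1V^{1/2}u_t^{R_1+1}
\]
is non-positive on each of the sets
\[
\{t=0,\ \ell\ge R_1\},\qquad\{R_1\le\ell<R_1+1\},\qquad\{t=\tfrac12,\ \ell<R_1+1\}.
\]

Step 2: comparison. Let $\varepsilon>0$ and $H=G_+^3\one_{\{\ell>R_1\}}$. This function is $\mathrm C^2$ in $y$, and it vanishes for $t=0$ and for $\ell<R_1+1$. We claim that $\partial_tH\le KL_t^\flat H$. If $H(t,y)>0$, then $H=G_+^3$ on $y+U$, and by Proposition~\ref{prop:sub} and convexity,
\[
\partial_tH\le3KG_+^2L_t^\flat G\le KL_t^\flat H .
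\]
If $H(t,y)=0$, then $\partial_tH=0\le L_t^\flat H$. The claim follows, and so $H(t,y)\le K\int_0^tL_r^\flat H(r,y)\dd r$.

Now $G_+\le F_0^2/\varepsilon$, which is bounded in $\L^1_y$, and $G$ has bounded derivatives up to order two. Hence $H(r)$ is bounded in $\mathrm W^{2,1}$, and $\int L_r^\flat H\dd y=0$. Integrating in $y$ gives $H=0$. In particular $G(\frac12,\cdot)\le0$ everywhere. Letting $\varepsilon\to0$, we get, with $R_2=R_1+R_0+2$,
\begin{equation}\label{eq:half}
\|Q(\tfrac12,0)g\|_{\L^2(y+B_1)}\le CV^{1/2}\big(\one_{B_{R_2}}*q^K_{[0,1/2]}\big)(y),\qquad y\in\R^N .
\end{equation}

Step 3: pointwise bound. Let $g,\tilde g$ be bumps in $z_0+B_1$ and $z_1+B_1$. We use translates of \eqref{eq:half} and of its counterpart for $Q(1,\frac12)^*$. Since $|B_1|\ge c/V$ and $\one_{B_{R_2}}*\one_{B_{R_2}}\le CV^{-1}\one_{B_{2R_2}}$,
\begin{align*}
\langle Q(1,0)g,\tilde g\rangle&=\frac1{|B_1|}\int\big\langle Q(\tfrac12,0)g,\,Q(1,\tfrac12)^*\tilde g\big\rangle_{\L^2(y+B_1)}\dd y\\
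&\le CV\big(\one_{B_{2R_2}}*q^K\big)(z_1-z_0).
\end{align*}
This bounds the kernel almost everywhere on $(z_1+B_1)\times(z_0+B_1)$. Countably many such sets cover $\R^{2N}$. Hence $Q(1,0)\le CV\one_{B_R}*q^K$ with $R=2R_2+2$, for all coefficients in $\cM(\lambda,\Lambda)$.

Step 4: large jumps. By \eqref{eq:meyer}, Lemma~\ref{lem:add} applies to $u(t)=\Gamma(t,0)g$ with $\mu_t=K\mu_t^\sharp$. Taking Fourier transforms shows that $\Exp(\bar\mu)*q^K=\e^{\bar\mu(\R^N)}p^K\le Cp^K$. The proposition follows.
\end{proof}

\section{Lower estimates}\label{sec:lower}

\subsection{Near-diagonal bound}

We prove a version of Nash's bound on the mean of the logarithm \cite{Nas,FS}, obtained for local kinetic equations in \cite{DN}. Our weight solves the constant coefficient equation, so that the error terms are controlled by its entropy dissipation. For related entropy comparisons of two diffusions, see \cite{BRS}.

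\begin{prop}[Near-diagonal lower bound]\label{prop:near}
For every $R>0$, we have $\Gamma(1,0)\ge cV\one_{B_R}$.
\end{prop}

\begin{proof}
Let $g$ be a bump in $B_R$, $f(t)=\Gamma(t,0)g$, $J=J_-=[\frac14,\frac12]$ and $0<\varepsilon\le V$. Constants do not depend on $\varepsilon$.

Step 1: the weight. By Lemmas~\ref{lem:diag}, \ref{lem:cons} and~\ref{lem:crude}, we have $f(t)\le CV$ for $t\in J$, and $m=\int_{B_{R+R_0}}f(\frac14)\ge c$. By Jensen's inequality, the probability density $\bar\omega=m^{-1}\one_{B_{R+R_0}}f(\frac14)$ satisfies
\[
\int\bar\omega\log(f(\tfrac14)+\varepsilon)\ge\log m-\log|B_{R+R_0}|\ge\log V-C .
\]
The logarithm on the left is bounded. Mollifying $\bar\omega$, we thus find a smooth probability density $\omega_0\le CV\one_{B_{R+R_0+1}}$ with
\begin{equation}\label{eq:start}
\int\omega_0\log(f(\tfrac14)+\varepsilon)\ge\log V-C .
\end{equation}
By Lemma~\ref{lem:geom}(iii), there is $1\le n\le C$ with $p_J^n\ge cV$ on $B_{R+R_0+2}$. Put $\omega(t)=p^n_{[1/4,t]}*\omega_0$ for $t\in J$, and $\omega_1=\omega(\frac12)$. The function $\omega$ is bounded, Lipschitz and in $\mathrm H^1_{t,z}$. Since $\omega_0\le Cp_J^n$, we have
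\begin{equation}\label{eq:omega}
cV\one_{B_1}\le\omega_1\le Cp_J^{2n}.
\end{equation}

Step 2: its entropy. For $r=2^j$, $j\ge0$, let $S_j=\{p_J^r\ge\frac12p_J^r(0)\}$. By \eqref{eq:doubling}, $|S_j|\le2D^j/V$. Using $\e^{-r\Psi}(1-\e^{-2n\Psi})\le\frac{2n}r\e^{-r\Psi/2}$, we get
\[
\int_{S_j^c}p_J^{2n}\le2\int\Big(1-\frac{p_J^r}{p_J^r(0)}\Big)p_J^{2n}=2\,\frac{p_J^r(0)-p_J^{r+2n}(0)}{p_J^r(0)}\le\frac{4nD}r .
\]
By \eqref{eq:omega}, the integral of $\omega_1$ over $\{\omega_1\le(2D)^{-j}V\}$ is therefore at most $C2^{-j}$. Summing in $j$ gives $\int\omega_1\log\omega_1\ge\log V-C$.

Apply \eqref{eq:chain} to the solution $\omega$, with $w=1$ and $\Phi(u)=\int_0^u\log(1+r/\alpha)\dd r$ for $\alpha>0$. As $u\log(u/\alpha)-u\le\Phi(u)\le u\log(1+u/\alpha)$, we obtain
\[
n\int_J\cE_t\big(\omega,\log(1+\omega/\alpha)\big)\dd t\le\log(\alpha+CV)+1-\int\omega_1\log\omega_1 .
\]
Letting $\alpha\to0$, Fatou's lemma gives
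\begin{equation}\label{eq:fisher}
\int_J\mathcal I(t)\dd t\le C,\qquad\mathcal I(t):=\int_{\omega>0}\frac{|\nabla_t\omega|^2}\omega\dd z+\frac12\iint_{\omega\omega'>0}\delta_h\omega\,\delta_h\log\omega\dd\nu\dd z .
\end{equation}
It also shows that the set of $(t,z,h)$ where exactly one of $\omega,\omega'$ vanishes is negligible.

Step 3: the logarithm of $f$. Let $u=\log(1+f/\varepsilon)$. We claim that
\begin{equation}\label{eq:log}
\frac{\mathrm d}{\mathrm dt}\int\omega u=-n\,\cE_t(\omega,u)-a_t\Big(f,\frac\omega{f+\varepsilon}\Big)\ge-C\,\mathcal I(t).
\end{equation}
The equality is \eqref{eq:chain}. The local integrand is
\[
-n\nabla_t\omega\cdot\nabla_tu-\bA\nabla_tu\cdot\nabla_t\omega+\omega\,\bA\nabla_tu\cdot\nabla_tu .
\]
It vanishes where $\omega=0$ and is at least $-C|\nabla_t\omega|^2/\omega$ elsewhere. Up to the factor $\frac12$, the non-local integrand is
\[
-n\,\delta_h\omega\,\delta_hu+k\big(\omega\e^{\delta_hu}+\omega'\e^{-\delta_hu}-\omega-\omega'\big).
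\]
It vanishes if $\omega=\omega'=0$. If $\omega\omega'>0$, write $\omega'=\e^{2b}\omega$ and $\delta_hu=b+y$. The integrand becomes
\[
2\sqrt{\omega\omega'}\,\big[k(\cosh y-1)-ny\sinh b-k(\cosh b-1)-nb\sinh b\big],
\]
whereas $\delta_h\omega\,\delta_h\log\omega=4\sqrt{\omega\omega'}\,b\sinh b$. We have $\cosh b-1\le b\sinh b$. Let $M=\max(2,2n/\lambda)$. If $|y|\le M|b|$, then $|y\sinh b|\le Mb\sinh b$. Otherwise, by convexity of $\sinh$ on $[0,\infty)$,
\[
n|y\sinh b|\le\frac{2n}M|y|\sinh\frac{|y|}2\le\frac{4n}M\sinh^2\frac y2\le\lambda(\cosh y-1).
\]
In both cases the bracket is at least $-Cb\sinh b$, which proves \eqref{eq:log}.

Step 4: conclusion. By \eqref{eq:start}, \eqref{eq:fisher} and \eqref{eq:log}, we have $\int\omega_1\log(f(\frac12)+\varepsilon)\ge\log V-C$. Choose $C_2$ with $f(\frac12)+\varepsilon\le C_2V$. The non-negative function $\log\big(C_2V/(f(\frac12)+\varepsilon)\big)$ then has integral at most $C$ against $\omega_1$. By \eqref{eq:omega}, its mean over $B_1$ is at most $C$. Letting $\varepsilon\to0$ gives
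\[
\frac1{|B_1|}\int_{B_1}\log f(\tfrac12)\ge\log V-C .
\]
The same holds for $\tilde f=\Gamma(1,\frac12)^*\tilde g$ if $\tilde g$ is a bump in $B_R$, using $J_+$. Jensen's inequality now yields
\[
\langle\Gamma(1,0)g,\tilde g\rangle\ge\int_{B_1}f(\tfrac12)\tilde f\ge c|B_1|V^2\ge cV .
\]
So the kernel is at least $cV$ almost everywhere on $B_R\times B_R$. The same is true on $(z_0+B_R)^2$ by translation, and we let $z_0$ range over a countable dense set.
\end{proof}

\subsection{Splitting off a constant coefficient}

\begin{prop}[Averaged lower bound]\label{prop:lower}
For every $0<\kappa<\lambda$ and $R>0$, we have $\Gamma(1,0)\ge cV\,\one_{B_R}*p^\kappa$.
\end{prop}

\begin{proof}
The form $\tilde a_t=a_t-\kappa\cE_t$ has coefficients in $\cM(\lambda-\kappa,4\Lambda^2/(\lambda-\kappa))$. Let $\widetilde\Gamma$ be its family of operators. Let $\cE_t^n$ be the bounded form with symbol $\psi_t^n=n(1-\e^{-\psi_t/n})$, so that $0\le\psi_t^n\le\psi_t$ and $\psi^n_t\to\psi_t$. For $0\le g\in\L^2$, let $f$ and $f_n$ be the solutions with datum $g$ for $a_t$ and for $\tilde a_t+\kappa\cE_t^n$. The difference $w=f_n-f$ satisfies
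\[
\frac12\frac{\mathrm d}{\mathrm dt}\|w\|_2^2\le-(\lambda-\kappa)\cE_t(w,w)+\kappa(\cE_t-\cE_t^n)(f,w)\le C(\cE_t-\cE_t^n)(f,f).
\]
By dominated convergence, $f_n(1)\to f(1)$ in $\L^2$.

Let $\mu_t$ be the positive measure with Fourier transform $\kappa n\,\e^{-\psi_t/n}$. By Duhamel's formula, $u(t)=\e^{\kappa nt}f_n(t)$ solves
\[
u(t)=\widetilde\Gamma(t,0)g+\int_0^t\widetilde\Gamma(t,r)(\mu_r*u(r))\dd r .
\]
Proposition~\ref{prop:near} for the class of $\tilde a_t$ and Lemma~\ref{lem:add} give
\[
f_n(1)\ge cV\,\e^{-\kappa n}\Exp(\bar\mu)*\one_{B_R}*g ,
\]
with $c$ independent of $n$. The Fourier transform of $\e^{-\kappa n}\Exp(\bar\mu)$ is $\exp(-\kappa\int_0^1\psi_t^n\dd t)$. The right-hand side therefore converges in $\L^2$ to $cV\,p^\kappa*\one_{B_R}*g$.
\end{proof}

\subsection{The two-sided estimate}

The averages are removed by applying the same propositions to constant coefficients.

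\begin{proof}[Proof of Theorem~\ref{thm:main}]
The kernel exists by Lemma~\ref{lem:diag}. Let $\kappa=(\kappa_-+\lambda)/2$ and $K=(\Lambda+\kappa_+)/2$. Apply Proposition~\ref{prop:upper} to the constant coefficient $\kappa_-$, with $\kappa$ in the role of $K$, and then Proposition~\ref{prop:lower} to $\Gamma$. For some $R\le C$, this gives
\[
p^{\kappa_-}\le CV\one_{B_R}*p^\kappa\le C\,\Gamma(1,0).
\]
Next apply Proposition~\ref{prop:upper} to $\Gamma$, and then Proposition~\ref{prop:lower} to the constant coefficient $\kappa_+$, with $K$ in the role of $\kappa$. For some $R'\le C$, this gives
\[
\Gamma(1,0)\le CV\one_{B_{R'}}*p^K\le Cp^{\kappa_+}.
\]
Undoing the changes of variables proves \eqref{eq:main}.

For the converse, the continuous kernels of $\Gamma^1(r,0)$ and $\Gamma^2(r,0)$ may be compared at the origin. This gives $\sV(r)\le C\sV(2r)$. The parabolic case was included throughout, with $M_t=I$.
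\end{proof}

\section{The case of stable diffusion operators}\label{sec:stable}

In this section, $\psi$ is positive off the origin and homogeneous of degree $2\beta$, with $0<\beta<1$. Thus $\sigma=0$ and $\nu$ is an arbitrary non-degenerate symmetric stable L\'evy measure. Constants may now depend on $\psi$.

\begin{thm}[Matching bounds for stable diffusion]\label{thm:stable}
There is $C=C(\psi,\lambda,\Lambda)$ such that
\[
C^{-1}\Gamma^1\le\Gamma\le C\,\Gamma^1
\]
almost everywhere, for all $s<t$ and all coefficients in $\cM(\lambda,\Lambda)$. This holds for both the kinetic and the parabolic equation.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, Remark~\ref{rem:examples} and the scaling $p^{\kappa\tau}(z)=\tau^{-N/2\beta}p^\kappa(\tau^{-1/2\beta}z)$, it suffices to prove that $p^{\kappa'}\le C_{\kappa,\kappa'}\,p^\kappa$ for all $\kappa,\kappa'>0$.

The function $\Psi=\Psi_{[0,1]}$ is a symmetric stable exponent on $\R^N$, positive off the origin. Hence, see \cite[Section 14]{Sat},
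\[
\Psi(\zeta)=\int_{\mathbb S^{N-1}}\int_\R(1-\cos(r\zeta\cdot e))\,|r|^{-1-2\beta}\dd r\,\varsigma(\mathrm de),
\]
where the finite measure $\varsigma$ is not carried by a hyperplane. Let $w(r)=\min(1,|r|^{-1-2\beta})$. Let $\mu_e$ be the image of $w(r)\dd r$ under $r\mapsto re$, and $\mu=\int\mu_e\,\varsigma(\mathrm de)$. With $M=N(1+2\beta)$, we claim that, as measures,
\begin{equation}\label{eq:stable}
\mu^{*(N+1)}\le C\mu^{*N},\qquad\mu^{*N}\ge c\,(1+|z|)^{-M}\dd z .
\end{equation}

Given directions $e_0,\dots,e_N$, choose a non-trivial relation $\sum c_ie_i=0$. Split the space of parameters $(r_0,\dots,r_N)$ according to the index $j$ that minimizes $|r_j/c_j|$ among those with $c_j\neq0$. On the $j$-th piece put $\tilde r_i=r_i-r_jc_i/c_j$ for $i\ne j$. Then $\sum_ir_ie_i=\sum_{i\ne j}\tilde r_ie_i$. Also $|\tilde r_i|\le2|r_i|$, so $w(r_i)\le8w(\tilde r_i)$. The change of variables to $(r_j,(\tilde r_i)_{i\ne j})$ has Jacobian one. Integrating out $r_j$ gives
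\[
\mu_{e_0}*\dots*\mu_{e_N}\le8^N\|w\|_1\sum_{j=0}^N\ \mathop{\ast}_{i\ne j}\mu_{e_i}.
\]
The first inequality in \eqref{eq:stable} follows by integrating over the directions. For the second, the set where $|\det(e_1,\dots,e_N)|\ge\delta$ has positive $\varsigma^{\otimes N}$ measure for some $\delta>0$. On this set, $\mu_{e_1}*\dots*\mu_{e_N}$ has a density bounded below by $c(1+|z|)^{-M}$.

Now write $p^\kappa=\e^{-\kappa\mu(\R^N)}\Exp(\kappa\mu)*g^\kappa$, where $g^\kappa$ has Fourier transform $\e^{-\kappa\Psi_0}$ and $\Psi_0$ is defined like $\Psi$ with $|r|^{-1-2\beta}-w(r)$ in place of $|r|^{-1-2\beta}$. The L\'evy measure of $\Psi_0$ has compact support. So $\Psi_0$ is smooth with polynomially bounded derivatives, and $\Psi_0\ge c|\zeta|^{2\beta}-C$. Thus each $g^\kappa$ is a probability density in the Schwartz class. By \eqref{eq:stable},
\[
g^{\kappa'}\le C(1+|z|)^{-M}\le C\mu^{*N}*g^\kappa,\qquad\Exp(\kappa'\mu)*\mu^{*N}\le C\mu^{*N}\le C\Exp(\kappa\mu).
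\]
Together these give $p^{\kappa'}\le Cp^\kappa$.
\end{proof}

\begin{rem}[Fractional diffusion]
For $\nu(\mathrm dh)=|h|^{-d-2\beta}\dd h$, \cite[Theorem 1.1]{HZ} states that $\Gamma^1(t,x,v,s,y,w)$ is comparable to
\[
\frac{\tau^{-d-d/\beta}}{(1+|\bar x|+|\bar v|)^{d+2\beta+1}\,\big(1+\min_{0\le r\le1}|\bar x-r\bar v|\big)^{d+2\beta-1}},
\]
where $\tau=t-s$, $\bar x=\tau^{-1-1/2\beta}(x-y-\tau w)$ and $\bar v=\tau^{-1/2\beta}(v-w)$. By Theorem~\ref{thm:stable}, so is $\Gamma$, for every measurable symmetric kernel comparable to $|v-v'|^{-d-2\beta}$. The upper bound is \cite[Theorem 1.1]{AN}.
\end{rem}

\begin{rem}[The conjecture of Kassmann, Kim and Kumagai]
Let $\mathsf J(v,\mathrm dv')\dd v$ be a symmetric jump measure comparable to $\nu(\mathrm dv'-v)\dd v$. Its Radon--Nikodym derivative has a symmetric Borel version $k$ with values in some $[\lambda,\Lambda]$. The parabolic case of Theorem~\ref{thm:stable} shows that the two heat kernels are comparable. This is the assertion conjectured in \cite[Section 1]{KKK}, for every non-degenerate symmetric stable process.
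\end{rem}

\section{The case of local diffusion operators}\label{sec:local}

Let $\sigma=I$ and $\nu=0$, so that $\cA=-\nabla_v\cdot(\bA\nabla_v)$. Condition \eqref{eq:D} holds by Remark~\ref{rem:examples}. With $\tau=t-s$, Kolmogorov's formula is
\[
\Gamma^\kappa=\Big(\frac{\sqrt3}{2\pi\kappa\tau^2}\Big)^d\e^{-\mathcal Q/\kappa},\qquad\mathcal Q=\frac{|v-w|^2}{4\tau}+\frac{3\,|x-y-\frac\tau2(v+w)|^2}{\tau^3}.
\]

\begin{thm}[Exact range of the Gaussian constants]\label{thm:endpoints}
If $0<\kappa_-<\lambda\le\Lambda<\kappa_+$, then
\[
C^{-1}\tau^{-2d}\,\e^{-\mathcal Q/\kappa_-}\le\Gamma(t,x,v,s,y,w)\le C\,\tau^{-2d}\,\e^{-\mathcal Q/\kappa_+}
\]
almost everywhere, with $C=C(d,\lambda,\Lambda,\kappa_\pm)$. For $d\ge2$, there is a symmetric $\bA$ with $\frac12I\le\bA\le I$ for which the upper bound with $\kappa_+=1$ fails for every $C$. There is also a symmetric $\bA$ with $I\le\bA\le\frac32I$ for which the lower bound with $\kappa_-=1$ fails for every $C$.
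\end{thm}

\begin{proof}
The bounds are those of Theorem~\ref{thm:main}. For the examples, let $b=\pm\frac14$ and $\vartheta=(4-2b)/(4-b)$. Thus $\vartheta=\frac{14}{15}$ if $b=\frac14$, and $\vartheta=\frac{18}{17}$ if $b=-\frac14$. Let $W(t,r)$, $r\in\R$, be the bounded solution of
\[
\partial_tW=(1-\tfrac b2)\,\partial_r^2W,\qquad W(0,r)=1/\cosh r .
\]
The inequalities $|\partial_rW|\le W$ and $|\partial_r^jW|\le C_jW$ hold at $t=0$ and are preserved by convolution. Set $u=W^\vartheta$ and $\gamma=\partial_ru/(2u)$. Then $|\gamma|\le1$, all derivatives of $\gamma$ are bounded, and the choice of $\vartheta$ gives
\begin{equation}\label{eq:u}
\partial_tu=(1-\tfrac b2)\,\partial_r^2u+\tfrac b4\,(\partial_ru)^2/u .
\end{equation}
Define $\bA=I$ for $t<0$, and for $t\ge0$,
\[
\bA(t,v)=I-b\,e\otimes e,\qquad e=(\gamma(t,v_2),1,0,\dots,0),\qquad F(t,v)=\e^{t-v_1}u(t,v_2).
\]
As $|e|^2\le2$, the two signs of $b$ give the stated bounds on $\bA$. We have $e\cdot\nabla F=\frac12\e^{t-v_1}\partial_ru$, hence
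\[
\nabla\cdot(\bA\nabla F)=\e^{t-v_1}\Big(u+\partial_r^2u-\tfrac b2\big(\partial_r^2u-\gamma\,\partial_ru\big)\Big)=\partial_tF
\]
by \eqref{eq:u}. For $t\ge0$ the coefficients are smooth with bounded derivatives, and $F$ grows at most exponentially. By the classical existence and uniqueness theory \cite[Chapter 1]{Fri}, $F(t)$ is the integral of $F(0)$ against the fundamental solution of this parabolic equation.

Since $\bA$ does not depend on $x$, integration in $x$ maps weak solutions of \eqref{eq:kin} with compactly supported data to weak solutions of the parabolic equation; \eqref{eq:weighted} provides the required integrability. A bound $\Gamma\le C\Gamma^1$ would therefore bound the parabolic fundamental solution by $C$ times the heat kernel. Applied to $F(0)$, it would give
\[
u(t,0)\le C\big(\e^{t\partial_r^2}u(0,\cdot)\big)(0),\qquad t>0 .
\]
As $t\to\infty$, the left-hand side is comparable to $t^{-\vartheta/2}$ and the right-hand side to $t^{-1/2}$. This is impossible for $b=\frac14$, where $\vartheta<1$. A bound $\Gamma\ge c\,\Gamma^1$ would give the reverse inequality, which is impossible for $b=-\frac14$, where $\vartheta>1$.
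\end{proof}

\end{document}
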